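\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[ruled,noend,resetcount,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newcommand{\ED}{\mathsf{ED}}
\newcommand{\WD}{\mathsf{D}}
\newcommand{\LCE}{\mathrm{LCE}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bunch}{\operatorname{bunch}}
\newcommand{\Dict}{\mathcal{F}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\ceil}[1]{\lceil #1 \rceil}
\newcommand{\floor}[1]{\lfloor #1 \rfloor}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ohtilde}{\tilde{\Oh}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
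\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Deterministic Algorithms for Approximating Edit Distance\\ in Near-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that edit distance can be approximated within a polylogarithmic factor in near-linear time without randomness.
For strings of total length $n$ and any constant $\eps>0$, we give a deterministic $(\log n)^{\Oh(1/\eps)}$-approximation algorithm that runs in $\Oh(n^{1+\eps})$ time.
The best deterministic ratio previously known for this running time was $n^{(1-\eps)/3+o(1)}$, due to Batu, Erg\"un, and Sahinalp [SODA 2006].
Our trade-off matches that of the randomized algorithm of Andoni, Krauthgamer, and Onak [FOCS 2010].
We also give a deterministic $\Oh(\log n)$-approximation algorithm that runs in $\Oh(n^{4/3+\eps})$ time.

Our starting point is an idea that Kociumaka and Saha [FOCS 2020] used for sublinear-time algorithms: a comparison that tolerates $g$ errors need not distinguish between shifts that differ by less than $g$.
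They implement such comparisons by random sampling.
We implement them with a sparse graph that approximates the edit distances between all substrings of a given length, and we use the same idea to build this graph deterministically.
\end{abstract}

\section{Introduction}
The edit distance $\ED(X,Y)$ counts the fewest insertions, deletions, and substitutions of single characters that turn a string $X$ into a string $Y$~\cite{Lev65}.
For strings of total length $n$, it can be computed in $\Oh(n^2)$ time, or in $\Ohtilde(n+k^2)$ time\footnote{We write $\Ohtilde(\cdot)$ to suppress factors polylogarithmic in $n$.} if the distance is $k$~\cite{LV88}.
Under the Strong Exponential Time Hypothesis, the exponent $2$ cannot be lowered~\cite{BI18}, so polynomially faster algorithms have to approximate.

With randomization, approximation is now well understood.
Building on the embedding of Ostrovsky and Rabani~\cite{OR07}, Andoni and Onak~\cite{AO12} obtained ratio $n^{o(1)}$ in $n^{1+o(1)}$ time.
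Andoni, Krauthgamer, and Onak~\cite{AKO10} achieved ratio $(\log n)^{\Oh(1/\eps)}$ in $\Oh(n^{1+\eps})$ time.
Following a quantum algorithm~\cite{BEGHS18}, a constant ratio was reached in truly subquadratic time by Chakraborty, Das, Goldenberg, Kouck\'y, and Saks~\cite{CDGKS18}, and in $\Oh(n^{1+\eps})$ time by Andoni and Nosatzki~\cite{AN20}.
This year brought approximation schemes, first in slightly subquadratic time~\cite{MR26} and then in $n^{1+o(1)}$ time~\cite{OAI26}.

This paper asks how much of this is possible \emph{deterministically}.
Randomness plays a structural role in the algorithms above.
There are too many pairs of substrings to compare, so most pairs are dismissed on the evidence of a small random sample or a random hash value.
If the sample is fixed, a few edits can corrupt all of it.
To the best of our knowledge, it has been open whether any deterministic algorithm achieves ratio $n^{o(1)}$ in $n^{2-\Omega(1)}$ time.

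\subsubsection*{Results on Deterministic Approximation}
The algorithm of Landau and Vishkin~\cite{LV88} yields a deterministic $\sqrt n$-approximation in $\Ohtilde(n)$ time.
Bar-Yossef, Jayram, Krauthgamer, and Kumar~\cite{BJKK04} lowered the ratio to $n^{3/7}$.
Batu, Erg\"un, and Sahinalp~\cite{BES06} obtained ratio $n^{(1-\eps)/3+o(1)}$ in $\Ohtilde(n^{1+\eps})$ time for $0\le\eps<1$, which is the best deterministic trade-off that we know of.
More recently, Kouck\'y and Saks~\cite{KoS23} gave a simple deterministic single-pass algorithm whose ratio is roughly the distance itself.
All these ratios are polynomial in $n$ in the worst case.
We prove the following for every constant $\eps>0$.

\paragraph*{Logarithmic Approximation}
An $\Oh(\log n)$-approximation of $k=\ED(X,Y)$ can be computed deterministically in $\Oh(n^{\eps}(n+(nk)^{2/3}))$ time, which is always $\Oh(n^{4/3+\eps})$ (Theorem~\ref{thm:log}).

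\paragraph*{Near-Linear Time}
A $(\log n)^{\Oh(1/\eps)}$-approximation of $\ED(X,Y)$ can be computed deterministically in $\Oh(n^{1+\eps})$ time.
In fact, within this time we can preprocess a length-$n$ string so that the distance between any two of its substrings can be approximated within this ratio in $\Oh(n^\eps)$ time (Theorem~\ref{thm:main}).

\subsection*{Technical Overview}
The Landau--Vishkin algorithm advances along each of $\Oh(k)$ diagonals using longest common extension (LCE) queries.
Goldenberg, Krauthgamer, and Saha~\cite{GKS19} allowed these queries to overlook some mismatches.
Kociumaka and Saha~\cite{KS20} observed that, once a query may overlook $g$ errors, changing the shift by $g$ costs no more than the query itself.
Hence, $g$ consecutive diagonals can be merged into one \emph{wide diagonal} and processed greedily.
If a query tolerates $\Theta(g)$ \emph{edits} rather than mismatches, then the number of rounds also drops by a factor of $g$, and $\Oh((k/g)^2)$ queries suffice.
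Our task is to answer such queries without sampling.

For this, we build a \emph{spanner}: a sparse graph whose distances approximate the edit distances between all length-$\ell$ substrings.
Suppose that we have a spanner for length $w=\ell/b$, where $b=n^{\eps^2}$, and we want to connect all pairs at distance about $r$ within a set $S$ of length-$\ell$ substrings.
For lengths $w,2w,4w,\ldots,\ell$, we try to describe the pieces of the strings in $S$ using a small dictionary.
Each dictionary is selected from the concatenations of two words of the previous one.
Every piece nominates a few candidate words, in the manner of the bunches of Thorup and Zwick~\cite{TZ05}, so that two pieces at distance $e$ have a common nominee that is only $\Oh(e)$ worse than the best candidate.
Popular nominees form the next dictionary.
An unpopular nominee identifies a subset of $S$ that is smaller by a factor of $n^\eps$, and we recurse on this subset.

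If two close strings share an unpopular nominee, then the recursion takes care of them.
Otherwise, each doubling of the length \emph{adds} $\Oh(r)$ to the error of their description, so both end up near the same word of the last dictionary, and we connect them.
Wide diagonals keep the recursion small.
Each piece tolerates an error of $r/b$, so it needs to be examined at only $\Oh(b)$ shifts.
A string therefore enters $b^{\Oh(1)}$ recursive calls, and the total growth over $\Oh(1/\eps)$ levels is $n^{\Oh(\eps)}$.

This argument needs exact distances to the dictionary words, because a constant-factor error at each doubling would add up to a polynomial factor.
Computing these distances is what limits the first algorithm to $n^{4/3+\eps}$ time.
To reach near-linear time, we replace each long substring by a string of $n^{\Oh(\eps)}$ letters that represent its shorter substrings.
Wide diagonals again let us keep few letters.
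A weighted edit distance between the new strings is a pseudometric that we can afford to evaluate exactly, so the same spanner construction applies.
Each such stage multiplies the length by $n^\eps$ and the ratio by $\Oh(\log n)$.

\subsubsection*{Organization}
Section~\ref{sec:prelim} collects notation and basic tools.
Section~\ref{sec:log} presents the $\Oh(\log n)$-approximation together with the spanner construction.
Section~\ref{sec:fast} presents the near-linear-time algorithm.

\subsubsection*{Further Remarks}
Several other ingredients come from earlier work.
Representing a string by overlapping substrings goes back to~\cite{BJKK04,OR07}.
Processing all substrings by increasing length, with a sparse graph for each length, is the framework of~\cite{AO12,AN20}, and~\cite{AN20} also needs its intermediate distances to be metrics.
Coarse grids of shifts and a distinction between dense and sparse substrings appear in~\cite{BEGHS18,CDGKS18}.
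Either clustering a set or splitting it in a data-dependent way is a familiar strategy in nearest neighbor search~\cite{Ind01,AR15}.
Our main new step is the dictionary argument of Section~\ref{sec:spanner}, which needs no sampling and loses only an additive term per doubling.

We do not match the best randomized ratios~\cite{AN20,OAI26}.
In particular, we leave open whether a constant ratio can be achieved deterministically in truly subquadratic time.

\section{Preliminaries}\label{sec:prelim}
We write $[i\dd j)=\{i,\ldots,j-1\}$ and $[i\dd j]=\{i,\ldots,j\}$.
A string $T$ of length $N$ is indexed cyclically, so the \emph{fragment} $T[x\dd x+\ell)=T[x]\cdots T[x+\ell-1]$ is defined for all $x\in\Z$ and $\ell\le N$.
We work in the word RAM model, and input characters can be compared in constant time.

We fix a constant $0<\eps\le\frac1{10}$ and assume that $n$ is large in terms of $\eps$.
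Factors hidden by $\Oh(\cdot)$ may depend on $\eps$, but the constants in the exponents $\Oh(\eps)$ and $\Oh(1/\eps)$ are absolute.
Throughout, $b$ and $L$ are the powers of two with
\[ n^{\eps^2}\le b<2n^{\eps^2}\qquad\text{and}\qquad n^{\eps}\le L<2n^{\eps}.\]
All lengths, costs, edge weights, and graph sizes will be integers bounded by a fixed polynomial in~$n$.
All algorithms are deterministic.

\paragraph*{Weighted edit distance}
Let $\mu$ be an integer-valued pseudometric on the alphabet, and let $\gamma\ge1$ be a power of two.
An \emph{alignment} of two strings is a non-crossing matching between their letters.
It pays $\mu(a,a')$ for each aligned pair $(a,a')$ and $\gamma$ for each unaligned letter.
We denote the minimum cost by $\WD(U,V)$.
The distance $\ED$ is the \emph{unit-cost} case, with $\gamma=1$ and $\mu(a,a')=1$ for $a\ne a'$.
Composing and concatenating alignments shows that $\WD$ is a pseudometric and that it is \emph{subadditive}: $\WD(UU',VV')\le \WD(U,V)+\WD(U',V')$.
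When $T$ is clear from context, we write $\WD_\ell(x,y)=\WD(T[x\dd x+\ell),T[y\dd y+\ell))$, and we define $\ED_\ell(x,y)$ analogously.

\begin{fact}\label{fct:basic}
The distance $\WD$ has the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item \emph{Trimming.} Removing the last (or the first) letter from both strings does not increase $\WD$.
\item \emph{Shifting.} $\WD_\ell(x,y)\le 2\gamma|x-y|$.
\item \emph{Stitching.} Let $0=i_0\le\cdots\le i_p=|U|$, let $s_0=0$ and $s_1,\ldots,s_p\in \Z$, and let $V$ be a string indexed by $\Z$. Then
\[\WD(U,V[0\dd |U|))\le \sum_{j=1}^p \WD\big(U[i_{j-1}\dd i_j),V[i_{j-1}+s_j\dd i_j+s_j)\big)+2\gamma\sum_{j=1}^p|s_j-s_{j-1}|.\]
\end{enumerate}
\end{fact}
\begin{proof}
(a) If the two last letters are aligned with each other or are both unaligned, we just drop them.
Otherwise, exactly one is unaligned.
Dropping both then saves $\gamma$ and leaves one other letter newly unaligned.

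(b) Delete $\min(\ell,|x-y|)$ letters at one end and insert as many at the other end.

(c) Start from $V[0\dd |U|)$. For $j=1,\ldots,p$, replace the suffix $V[i_{j-1}+s_{j-1}\dd |U|+s_{j-1})$ by $V[i_{j-1}+s_j\dd |U|+s_j)$.
As in (b), this costs at most $2\gamma|s_j-s_{j-1}|$.
The result is the concatenation of the $p$ fragments of $V$ in the statement, and subadditivity applies.
\end{proof}

\paragraph*{Wide diagonals}
The next fact breaks an optimal alignment into pieces.
Its second part is the form in which we use the wide diagonals of~\cite{KS20}.

\begin{fact}\label{fct:wide}
Let $\WD_\ell(x,y)\le e$.
\begin{enumerate}[label={\rm(\alph*)}]
\item There are a non-decreasing function $c:[0\dd \ell]\to[0\dd e]$ and a function $\Delta:[0\dd\ell]\to\Z$ such that $c(0)=\Delta(0)=0$ and, for all $i\le j$,
\[\gamma|\Delta(j)-\Delta(i)|\le c(j)-c(i)\quad\text{and}\quad \WD_{j-i}(x+i,\,y+i+\Delta(i))\le 2(c(j)-c(i)).\]
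\item Assume unit costs and let $g\ge1$ be an integer.
Call a maximal interval on which $\floor{c/g}$ is constant a \emph{segment}; there are at most $e/g+1$ segments.
There is a function $u:[0\dd \ell]\to\Z$, constant on each segment, such that $u(0)=0$, $\sum_i|u(i+1)-u(i)|\le 2e/g$, and, for all $i\le j$,
\[\ED_{j-i}(x+i,\,y+i+g\cdot u(i))\le 2(c(j)-c(i))+4(g-1).\]
\end{enumerate}
\end{fact}
\begin{proof}
(a) View an optimal alignment as a monotone path from $(0,0)$ to $(\ell,\ell)$.
Let $(i,i+\Delta(i))$ be its first point with first coordinate $i$, and let $c(i)$ be the cost paid up to this point.
The part between the points for $i$ and $j$ aligns two fragments whose lengths differ by $|\Delta(j)-\Delta(i)|$, which gives the first inequality.
Changing the length of the second fragment to $j-i$ costs $\gamma|\Delta(j)-\Delta(i)|$, which gives the second one.

(b) Set $u(i)=\floor{\Delta(i')/g}$, where $i'$ is the first position in the segment of $i$.
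By (a), the values $\Delta(i')$ have total variation at most $e$.
There are at most $e/g$ changes of segment, and rounding adds at most $1$ to the change of $u$ at each of them.
Finally, $|\Delta(i)-g\cdot u(i)|\le 2(g-1)$, so the last inequality follows from (a) and shifting.
\end{proof}

\paragraph*{Spanners}
Our graphs are undirected and have non-negative integer weights.
We write $|G|$ for the number of vertices and edges of $G$, and $\dist_G$ for the shortest-path distance.

\begin{definition}
Let $d$ be a pseudometric on a finite set.
A graph $G$ on this set is an \emph{$(\alpha,R)$-spanner} of $d$ if $\dist_G(x,y)\ge d(x,y)$ for all $x,y$, and $\dist_G(x,y)\le\alpha\cdot d(x,y)$ whenever $d(x,y)\le R$.
For $R=\infty$, we call $G$ an \emph{$\alpha$-spanner}.
\end{definition}

The first condition holds as soon as each edge $xy$ has weight at least $d(x,y)$.
A \emph{star of weight $a$} on a set joins one of its elements to all the others by edges of weight $a$.
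For example, we get a $2$-spanner of $\ED_1$ from a star of weight $1$ on all positions and a star of weight $0$ on the occurrences of each character.

We access spanners through the sparse covers of Awerbuch and Peleg~\cite{AP90,ABCP98}.
We include a proof of the version that we need.

\begin{lemma}\label{lem:cover}
There is an integer constant $\kappa=\kappa(\eps)$ with the following property.
Given a graph $G$ and an integer \emph{scale} $s\ge0$, in $\Ohtilde(b^2|G|)$ time one can partition the vertices into \emph{clusters} of $\dist_G$-diameter at most $\kappa s$ so that each vertex is within distance $s$ of $\Oh(b\log n)$ clusters.
For each vertex, the algorithm lists these clusters and the distances to them.
\end{lemma}
\begin{proof}
We work in phases.
A phase starts with $G'=G$ and with all unclustered vertices \emph{active}.
It maintains the invariant that $G'$ contains the entire radius-$s$ ball in $G$ around each active vertex.
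The \emph{volume} of a vertex set is the sum of $1+\deg_G(v)$ over its elements.

While some vertex $v$ is active, let $B(t)$ be the radius-$t$ ball around $v$ in $G'$.
We find the least $t\in\{0,2s,4s,\ldots\}$ such that both the volume and the number of active vertices grow by a factor of at most $b$ from $B(t)$ to $B(t+2s)$.
Each of the two quantities can fail this test only $\Oh(\log_b|G|)=\Oh(1)$ times, so $t=\Oh(s)$.
We make the active vertices of $B(t)$ a cluster, deactivate $B(t+2s)$, and delete $B(t+s)$ from $G'$.

The radius-$s$ ball around an active vertex outside $B(t+2s)$ does not meet $B(t+s)$, so the invariant is preserved.
By the invariant, all vertices within distance $s$ of the new cluster lie in $B(t+s)$.
Thus, each vertex is within distance $s$ of at most one cluster per phase.
A phase clusters at least a $1/b$ fraction of the active vertices, so there are $\Oh(b\log n)$ phases.
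Dijkstra's algorithm finds the balls and the distances to the new cluster in time near-linear in the volume of $B(t+2s)$.
This volume is at most $b$ times the deleted volume, so a phase takes $\Ohtilde(b|G|)$ time.
\end{proof}

\section{Logarithmic Approximation}\label{sec:log}
Suppose for now that $|X|=|Y|=m$, and let $T=XY$.
Let $\LCE_r(x,y)$ be the largest $\ell\in[0\dd m]$ with $\ED_\ell(x,y)\le r$.
By trimming, all smaller $\ell$ satisfy this inequality too.
We write $\LCE_{r,\theta}(x,y)$ for an arbitrary integer between $\LCE_r(x,y)$ and $\LCE_\theta(x,y)$.
Algorithm~\ref{alg:greedy} adapts the greedy algorithm of~\cite[Section~4]{KS20} to these queries.

\begin{algorithm}[ht]
$J:=\floor{3k/g}+1$\;
$d_{0,0}:=0$; all other entries $d_{j,u}$ are initially $-\infty$\;
\For{$j:=1$ \KwSty{to} $J$}{
  \For{$u:=-j$ \KwSty{to} $j$}{
    $i:=\min(m,\,1+\max(d_{j-1,u-1},d_{j-1,u},d_{j-1,u+1}))$\;\label{ln:start}
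    $d_{j,u}:=\min(m,\,i+\LCE_{6g,\theta}(i,\,m+i+gu))$\;
  }
}
\lIf{$d_{J,u}=m$ for some $u$}{\Return{YES}}
\lElse{\Return{NO}}
\caption{Greedy algorithm on diagonals of width $g$}\label{alg:greedy}
\end{algorithm}

\begin{lemma}\label{lem:greedy}
If $\ED(X,Y)\le k$, then Algorithm~\ref{alg:greedy} returns YES.
If it returns YES, then $\ED(X,Y)\le J(\theta+2g+1)$.
\end{lemma}
\begin{proof}
Suppose that $\ED(X,Y)=\ED_m(0,m)\le k$.
Let $I_1,\ldots,I_p$ be the segments from Fact~\ref{fct:wide}(b), and let $u_1=0,u_2,\ldots,u_p$ be the values of $u$ on them.
Set $j_1=1$ and $j_a=j_{a-1}+\max(1,|u_a-u_{a-1}|)$, so that $j_p\le J$.
We show by induction that $d_{j_a,u_a}\ge\max I_a$.

Each round can change $u$ by one, and it advances by at least one position unless $m$ has been reached.
Hence, the value $i$ in Line~\ref{ln:start} for the entry $(j_a,u_a)$ is at least $\min I_a$.
If $i\ge\max I_a$, we are done.
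Otherwise, $i\in I_a$, and Fact~\ref{fct:wide}(b) gives $\ED_{\max I_a-i}(i,m+i+gu_a)\le 6(g-1)$.
So the query reaches $\max I_a$, which completes the induction.
In particular, $d_{j_p,u_p}=m$, and thus $d_{J,u_p}=m$.

Conversely, suppose that $d_{J,u}=m$, and trace this entry back to $d_{0,0}$.
This cuts $X$ into $J$ pieces.
Each piece is within distance $\theta+1$ of the fragment that it faces at its shift, and consecutive shifts differ by at most $g$, starting from $0$.
Stitching yields the bound.
\end{proof}

The queries are answered using the following result, which we prove in Section~\ref{sec:spanner}.
Its weighted case is needed in Section~\ref{sec:fast}.

\begin{proposition}\label{prp:spanner}
Let $T$ be a string of length $N\le n^2$, and let $\ell\le N$ and $R$ be powers of two.
Given an $\Oh(1)$-spanner of $\WD_1$ of size $Nn^{\Oh(\eps)}$, one can construct an $(\Oh(\log n),R)$-spanner of $\WD_\ell$ of size $Nn^{\Oh(\eps)}$.
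The running time is
\begin{enumerate}[label={\rm(\alph*)}]
\item $NR\cdot n^{\Oh(\eps)}$ for unit costs, and
\item $N\ell^2\cdot n^{\Oh(\eps)}$ if $\mu$ can be evaluated in $n^{\Oh(\eps)}$ time.
\end{enumerate}
\end{proposition}

\begin{theorem}\label{thm:log}
For every constant $\eps>0$, there is a deterministic algorithm that, given strings $X$ and $Y$ of total length $n$, returns a value between $\ED(X,Y)$ and $\Oh(\log n)\cdot\ED(X,Y)$ in time $\Oh(n^\eps(n+(n\cdot\ED(X,Y))^{2/3}))$.
\end{theorem}
\begin{proof}
We cut $z=||X|-|Y||$ characters off the end of the longer string and let $e$ be the distance between the resulting strings.
Since $z\le\ED(X,Y)$, we have $\ED(X,Y)\le z+e\le3\,\ED(X,Y)$, so it suffices to approximate $e$.
If $e\le\ceil{\sqrt n}$, the Landau--Vishkin algorithm finds $e$ in $\Ohtilde(n)$ time.
Otherwise, we run Algorithm~\ref{alg:greedy} for $k=2\ceil{\sqrt n},4\ceil{\sqrt n},\ldots$ until it returns YES.
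By Lemma~\ref{lem:greedy}, this happens with $k<2e$.
In each run, $g$ is the largest power of two not exceeding $(k^2/n)^{1/3}$; note that $g\le k$.

To support the queries, we build a $(\lambda,8g)$-spanner of $\ED_\ell$ for each power of two $\ell\le m$, where $\lambda=\Oh(\log n)$ is the integer given by Proposition~\ref{prp:spanner}(a).
We apply Lemma~\ref{lem:cover} to it at scale $s=8g\lambda$.
A pair $(x,y)$ \emph{passes at length $\ell$} if $y$ is within distance $s$ of the cluster of $x$.
It passes if $\ED_\ell(x,y)\le 8g$, and passing implies $\ED_\ell(x,y)\le(\kappa+1)s$.

For an arbitrary length $\ell'\in[\ell\dd2\ell)$, we say that $(x,y)$ passes if both $(x,y)$ and $(x+\ell'-\ell,y+\ell'-\ell)$ pass at length $\ell$.
By trimming and subadditivity,
\begin{equation}\label{eq:two}
\ED_{\ell'}(x,y)\text{ lies between the maximum and the sum of }\ED_\ell(x,y),\ \ED_\ell(x+\ell'-\ell,y+\ell'-\ell).
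\end{equation}
Thus, $(x,y)$ passes if $\ED_{\ell'}(x,y)\le 8g$, and passing implies $\ED_{\ell'}(x,y)\le\theta:=2(\kappa+1)s$.
Every pair passes at length $0$.
Binary search finds a length $\ell'$ at which $(x,y)$ passes and such that $\ell'=m$ or $(x,y)$ fails at length $\ell'+1$.
This is a valid value of $\LCE_{6g,\theta}(x,y)$, and it is found in $\Ohtilde(1)$ time.

We return $z+J(\theta+2g+1)$ for the first run that says YES.
The second summand is at least $e$ by Lemma~\ref{lem:greedy}, and it is $\Oh(k\log n)=\Oh(e\log n)$.
A run takes $n^{1+\Oh(\eps)}g+\Ohtilde(k^2/g^2)=n^{\Oh(\eps)}(nk)^{2/3}$ time.
Rescaling $\eps$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:spanner}}\label{sec:spanner}
We first describe how a piece of a string nominates dictionary words.
For the shortest pieces, we use the spanner that is already available.

\begin{lemma}\label{lem:base}
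Given an $(\alpha,R)$-spanner $G$ of $\WD_w$, in $\Ohtilde(b^2|G|)$ time one can assign to each position $p$ a set $\bunch(p)$ of $\Ohtilde(b)$ positions with the following property.
If $\WD_w(p,q)\le R$, then some $f\in\bunch(p)\cap\bunch(q)$ satisfies $\WD_w(p,f)\le2\kappa\alpha\cdot\WD_w(p,q)$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:cover} at the $\Oh(\log n)$ scales $s\in\{0,1,2,4,\ldots\}$ needed to reach all finite distances in $G$, and we pick a representative of each cluster.
For each scale $s$, the set $\bunch(p)$ receives the representatives of all clusters within distance $s$ of $p$.
Given $p$ and $q$, take a scale with $\dist_G(p,q)\le s\le2\dist_G(p,q)$, and let $f$ represent the cluster of $p$.
Then $f$ is in both bunches, and $\WD_w(p,f)\le\kappa s\le2\kappa\alpha\cdot\WD_w(p,q)$.
\end{proof}

For longer pieces, we use the bunches of Thorup and Zwick~\cite{TZ05}, with greedy hitting sets in place of random samples as in~\cite{RTZ05}.
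What matters for us is that $d(p,F)=\min_{f\in F}d(p,f)$ appears with coefficient $1$ in the following bound.

\begin{lemma}\label{lem:bunch}
Let $d$ be a pseudometric on $P\cup F$, where $|P|\le n^{\Oh(1)}$ and $1\le|F|\le b^h$ for a constant $h$.
Given the distances on $P\times F$, in $\Ohtilde(b|P||F|)$ time one can assign to each $p\in P$ a set $\bunch(p)\subseteq F$ of size $\Ohtilde(b)$ with the following property.
For all $p,q\in P$, some $f\in\bunch(p)\cap\bunch(q)$ satisfies
\[ d(p,f)\le d(p,F)+2h\cdot d(p,q).\]
\end{lemma}
\begin{proof}
Let $z=\ceil{b(1+\ln|P|)}$ and $A_0=F$.
Let $N_i(p)$ consist of the $\min(z,|A_i|)$ elements of $A_i$ nearest to $p$, with ties broken arbitrarily.
If $|A_i|\le z$, we stop.
Otherwise, we greedily select $A_{i+1}\subseteq A_i$ that intersects $N_i(p)$ for every $p\in P$.
Each greedy choice hits at least a $z/|A_i|$ fraction of the remaining sets, so $|A_{i+1}|\le\frac{|A_i|}{z}(1+\ln|P|)\le|A_i|/b$.
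Hence, we stop at an index $i\le h$.
We set $\bunch(p)=\bigcup_iN_i(p)$.

Given $p$ and $q$, let $f_i\in N_i(p)$ attain $d(p,A_i)$.
If $f_i\notin N_i(q)$, then $A_{i+1}$ exists and contains an element of $N_i(q)$, so $d(q,A_{i+1})\le d(q,f_i)$.
By the triangle inequality,
\[d(p,f_{i+1})\le d(p,q)+d(q,f_i)\le d(p,f_i)+2d(p,q).\]
At the last index, we have $f_i\in A_i=N_i(q)$.
The first $f_i$ that belongs to $N_i(q)$ therefore has the required property.
\end{proof}

The next lemma is the core of the construction.
It connects all close pairs within a given set of positions.

\begin{lemma}\label{lem:split}
Let $w$, $\ell$, and $r$ be powers of two with $w\le\ell\le\min(bw,N)$.
Suppose that we have the bunches of Lemma~\ref{lem:base} for an $(\alpha,12r)$-spanner of $\WD_w$, where $\alpha$ is an integer.
For some $\rho=\Oh((\alpha+\log n)r)$, given a set $S$ of positions, one can construct a graph $H$ on $S$ such that
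\begin{itemize}
\item each edge $xy$ of $H$ has weight at least $\WD_\ell(x,y)$, and
\item $\dist_H(x,y)\le4\rho$ for all $x,y\in S$ with $\WD_\ell(x,y)\le 5r$.
\end{itemize}
The graph has size $|S|n^{\Oh(\eps)}$.
The construction takes $|S|n^{\Oh(\eps)}$ time and as many evaluations of $d:=\min(\WD,\rho)$.
Each argument of $d$ has length at most $\ell$ and is a concatenation of at most $b$ fragments of $T$.
\end{lemma}

\SetKwFunction{Connect}{Connect}
\begin{algorithm}[t]
\For{$j:=0$ \KwSty{to} $t$}{
  $P_j:=$ the level-$j$ probes of all $x\in S$\;
  \lIf{$j=0$}{take the bunches of $P_0$ from Lemma~\ref{lem:base}}
  \lElse{compute the bunches of $P_j$ by Lemma~\ref{lem:bunch} with $F=\{ff':f,f'\in\Dict_{j-1}\}$}
  $\Dict_j:=\emptyset$\;
  \ForEach{word $f$ in one of these bunches}{
    $S_f:=\{x\in S: f\text{ is in the bunch of some level-$j$ probe of }x\}$\;
    \lIf{$|S_f|>|S|/L$}{insert $f$ into $\Dict_j$}
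    \lElse{\Connect{$S_f$}}\label{ln:rec}
  }
  \lIf{$\Dict_j=\emptyset$}{\Return{}}
}
\ForEach{$f\in\Dict_t$}{
  add to $H$ a star of weight $2\rho$ on $\{x\in S: d(T[x\dd x+\ell),f)<\rho\}$\;\label{ln:star}
}
\caption{\protect\Connect{$S$}}\label{alg:connect}
\end{algorithm}

\begin{proof}
We set
\[ t=\log_2\tfrac{\ell}{w},\qquad g=\max\big(1,\tfrac{r}{b\gamma}\big),\qquad h=\ceil{2\log_b(b^4L)},\qquad \rho=24r(\kappa\alpha+ht)+6r.\]
Note that $g$ is an integer, $h=\Oh(1)$, and $d$ is a subadditive pseudometric.

\paragraph*{Algorithm}
For $j\in[0\dd t]$, let $w_j=2^jw$.
The \emph{level-$j$ probes} of a position $x$ are the fragments of length $w_j$ that start at $x+iw_j+s$, where $i\in[0\dd\ell/w_j)$ and $s$ is a multiple of $g$ with $|s|\le5r/\gamma$.
There are at most $b(10b+1)$ of them.
A \emph{level-$j$ word} is a concatenation of $2^j$ fragments of length $w$, and it is identified by the list of their starting positions.
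Algorithm~\ref{alg:connect} selects a dictionary $\Dict_j$ of level-$j$ words for each $j$.
Every recursive call builds its own dictionaries.

\paragraph*{Size and running time}
We check by induction on $j$ that $|\Dict_j|\le b^4L$.
For $j>0$, the inductive hypothesis gives $|F|\le b^h$, so Lemma~\ref{lem:bunch} applies.
At every level, a bunch thus has size $\Ohtilde(b)$.
Consequently, a position belongs to $\Ohtilde(b^3)\le b^4$ sets $S_f$, even when we count over all levels.
The sizes $|S_f|$ sum to at most $b^4|S|$, so at most $b^4L$ of them exceed $|S|/L$.

It follows that a call, apart from its recursive calls, uses $|S|n^{\Oh(\eps)}$ time, evaluations of $d$, and edges.
A recursive call receives a non-empty set of size at most $|S|/L$, so the depth is at most $\log_LN\le2/\eps$.
The total size of the sets grows by a factor of at most $b^4$ per level of the recursion.
Overall, it grows by at most $b^{8/\eps}=\Oh(n^{8\eps})$.

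\paragraph*{Correctness}
The endpoints of an edge added in Line~\ref{ln:star} are both at $\WD$-distance less than $\rho$ from the same word, so the weight $2\rho$ is large enough.

Now, let $x,y\in S$ satisfy $\WD_\ell(x,y)\le5r$.
If they are passed together to a recursive call in Line~\ref{ln:rec}, we are done by induction on $|S|$.
We henceforth assume that they are not.
This means that
\begin{equation}\label{eq:popular}
\text{a word in the bunches of level-$j$ probes of both $x$ and $y$ belongs to $\Dict_j$.}
\end{equation}
Take $c$ and $\Delta$ from Fact~\ref{fct:wide}(a), and note that $|\Delta|\le5r/\gamma$.
Let $p_{j,i}$ be the level-$j$ probe of $x$ that starts at $x+iw_j$.
Let $q_{j,i}$ be the level-$j$ probe of $y$ that starts at $y+iw_j+s$, where $s$ is $\Delta(iw_j)$ rounded towards zero to a multiple of $g$.
By shifting, this rounding costs at most $2\gamma(g-1)\le2r/b$.
There are at most $b$ indices $i$, so for every level $j$,
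\begin{equation}\label{eq:pairs}
\sum_i\WD(p_{j,i},q_{j,i})\le\sum_i\Big(2\big(c((i+1)w_j)-c(iw_j)\big)+\tfrac{2r}{b}\Big)\le12r.
\end{equation}

\begin{claim}\label{clm:dict}
For each $j\in[0\dd t]$, we have $\Dict_j\ne\emptyset$ and $\sum_id(p_{j,i},\Dict_j)\le24r(\kappa\alpha+hj)$.
\end{claim}
\begin{proof}
For $j=0$, inequality~\eqref{eq:pairs} lets us apply Lemma~\ref{lem:base} to each pair $p_{0,i},q_{0,i}$.
By~\eqref{eq:popular}, the resulting word is in $\Dict_0$, so $d(p_{0,i},\Dict_0)\le2\kappa\alpha\cdot\WD(p_{0,i},q_{0,i})$.
Summing over $i$ gives the bound.

For $j>0$, the probe $p_{j,i}$ is the concatenation of $p_{j-1,2i}$ and $p_{j-1,2i+1}$.
By subadditivity,
\[d(p_{j,i},F)\le d(p_{j-1,2i},\Dict_{j-1})+d(p_{j-1,2i+1},\Dict_{j-1}).\]
By~\eqref{eq:popular}, the word that Lemma~\ref{lem:bunch} provides for $p_{j,i}$ and $q_{j,i}$ is in $\Dict_j$.
Hence,
\[d(p_{j,i},\Dict_j)\le d(p_{j,i},F)+2h\cdot\WD(p_{j,i},q_{j,i}).\]
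Summing over $i$ and using~\eqref{eq:pairs}, we see that the sum for level $j$ exceeds the sum for level $j-1$ by at most $24hr$.
\end{proof}

For $j=t$, the claim yields a word $f\in\Dict_t$ with $d(T[x\dd x+\ell),f)\le\rho-6r$.
Then $d(T[y\dd y+\ell),f)\le\rho-r$.
Both $x$ and $y$ thus belong to the star of $f$, and $\dist_H(x,y)\le4\rho$.
\end{proof}

Combining all thresholds $r$ gives a spanner for a length up to $b$ times larger.

\begin{lemma}\label{lem:step}
Let $w$, $\ell$, and $R$ be powers of two with $w\le\ell\le\min(bw,N)$, and let $\alpha=\Oh(\log n)$.
Given an $(\alpha,16R)$-spanner of $\WD_w$ of size $Nn^{\Oh(\eps)}$, one can construct an $(\Oh(\alpha+\log n),R)$-spanner of $\WD_\ell$ within the time bounds of Proposition~\ref{prp:spanner}.
Its size is $Nn^{\Oh(\eps)}$, and this bound does not depend on the size of the given spanner.
\end{lemma}
\begin{proof}
The new graph $G$ has three kinds of edges.
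\begin{enumerate}
\item We add a star of weight $0$ on each class of positions at $\WD_\ell$-distance $0$.
We have $\WD_\ell(x,y)=0$ exactly when $\WD_w(x+iw,y+iw)=0$ for all $i\in[0\dd\ell/w)$.
The classes for $\WD_w$ are the components of the zero-weight edges in the given spanner, so sorting finds the classes for $\WD_\ell$.
\item We join consecutive positions by edges of weight $2\gamma$.
\item For each power of two $r\le\min(R,2\gamma\ell)$, we add the graph of Lemma~\ref{lem:split} for the set $S_r$ of multiples of $\max(1,r/\gamma)$ in $[0\dd N)$.
\end{enumerate}
Each edge $xy$ has weight at least $\WD_\ell(x,y)$.
Suppose that $0<\WD_\ell(x,y)\le R$.
Since $\WD_\ell\le2\gamma\ell$, one of the thresholds satisfies $r/2<\WD_\ell(x,y)\le r$.
Round $x$ and $y$ down to $x',y'\in S_r$.
Edges of the second kind give $\dist_G(x,x'),\dist_G(y,y')\le2r$.
Hence, $\WD_\ell(x',y')\le5r$, and $\dist_G(x,y)\le4r+4\rho=\Oh(\alpha+\log n)\cdot\WD_\ell(x,y)$.

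It remains to account for the $|S_r|n^{\Oh(\eps)}$ evaluations of $\min(\WD,\rho)$ for each $r$.
The textbook dynamic program uses $\Oh(\ell^2)$ steps and evaluations of $\mu$, which gives bound (b).
For unit costs, the Landau--Vishkin algorithm~\cite{LV88} uses $\Oh(\rho^2)$ steps and exact LCE queries.
Such queries on fragments of $T$ take $\Oh(1)$ time after $\Ohtilde(N)$ preprocessing, so they take $\Oh(b)$ time on concatenations of $b$ fragments.
Since $|S_r|=\Oh(N/r)$ and $\rho=\Oh(r\log n)$, threshold $r$ costs $Nr\cdot n^{\Oh(\eps)}$ time, which gives bound (a).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:spanner}]
Let $a=\ceil{\log_b\ell}=\Oh(1)$.
For $i=1,\ldots,a$, we use Lemma~\ref{lem:step} to construct an $(\alpha_i,16^{a-i}R)$-spanner for length $\min(b^i,\ell)$.
We have $\alpha_0=\Oh(1)$ and $\alpha_i=\Oh(\alpha_{i-1}+\log n)$, so $\alpha_a=\Oh(\log n)$.
\end{proof}

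\section{Improved Running Time}\label{sec:fast}
Proposition~\ref{prp:spanner}(a) is fast only for small distances, whereas Proposition~\ref{prp:spanner}(b) is fast for all distances provided that the fragments are short.
We now use a spanner for one length to make longer fragments look short.
In this section, $T$ is a string of length $n$, and $\ED_\ell$ refers to $T$.
The following result is proved in Section~\ref{sec:stage}.

\begin{proposition}\label{prp:stage}
Let $w$ and $\ell$ be powers of two with $w<\ell\le\min(Lw,n)$, and let $\alpha$ be polylogarithmic in $n$.
Given an $\alpha$-spanner of $\ED_w$ of size $\Ohtilde(bn)$, one can construct an $\Oh(\alpha\log n)$-spanner of $\ED_\ell$ of size $\Ohtilde(bn)$ in $n^{1+\Oh(\eps)}$ time.
\end{proposition}

We also need a distance oracle whose answers form a pseudometric.
It comes from a standard embedding into $\ell_\infty$ by distances to sets; cf.~\cite{Mat96,AN20}.

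\begin{lemma}\label{lem:oracle}
Given a connected graph $G$, after $\Ohtilde(b^2|G|)$ preprocessing one can evaluate in $\Ohtilde(b)$ time an integer-valued pseudometric $\delta$ with $\dist_G\le\delta\le2(\kappa+1)\dist_G$.
\end{lemma}
\begin{proof}
Let $G'$ be $G$ with all weights multiplied by $\kappa+1$.
We apply Lemma~\ref{lem:cover} to $G'$ at the $\Oh(\log n)$ scales $s\in\{1,2,4,\ldots\}$ needed to reach all distances in $G$.
For each cluster $C$ at scale $s$, let $\psi_{s,C}(x)=\max(0,s-\dist_{G'}(x,C))$.
We set $\delta(x,y)=2\max_{s,C}|\psi_{s,C}(x)-\psi_{s,C}(y)|$.
This is a pseudometric, and $\delta\le2\dist_{G'}$.
Each vertex has $\Ohtilde(b)$ non-zero values $\psi_{s,C}$, all provided by Lemma~\ref{lem:cover}.

If $\dist_G(x,y)>0$, take the scale with $s\le\dist_G(x,y)<2s$ and the cluster $C$ of $x$.
Then $\dist_{G'}(y,C)\ge(\kappa+1)s-\kappa s=s$.
So $\psi_{s,C}(x)=s$ and $\psi_{s,C}(y)=0$, which gives $\delta(x,y)\ge2s$.
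\end{proof}

\begin{theorem}\label{thm:main}
For every constant $0<\eps<1$, a string $T$ of length $n$ can be preprocessed deterministically in $\Oh(n^{1+\eps})$ time so that, given two of its fragments $U$ and $V$, a value between $\ED(U,V)$ and $(\log n)^{\Oh(1/\eps)}\cdot\ED(U,V)$ can be computed deterministically in $\Oh(n^\eps)$ time.
In particular, for $T=XY$, this approximates $\ED(X,Y)$ in $\Oh(n^{1+\eps})$ time.
\end{theorem}
\begin{proof}
We start from the $2$-spanner of $\ED_1$ given in Section~\ref{sec:prelim}.
Each power of two $\ell\le n$ is reached after at most $\ceil{1/\eps}$ applications of Proposition~\ref{prp:stage}.
Lemma~\ref{lem:oracle} then gives a pseudometric $\delta_\ell$ with $\ED_\ell\le\delta_\ell\le\alpha\cdot\ED_\ell$, where $\alpha=\Oh((\log n)^{\ceil{1/\eps}})$.

Suppose that $U$ and $V$ start at $x$ and $y$.
Let $z=||U|-|V||$ and $\ell'=\min(|U|,|V|)$.
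If $\ell'=0$, we return $z$.
Otherwise, we take the power of two $\ell$ with $\ell'\in[\ell\dd2\ell)$ and return
\[z+\delta_\ell(x,y)+\delta_\ell(x+\ell'-\ell,\,y+\ell'-\ell).\]
We have $\ED(U,V)\le z+\ED_{\ell'}(x,y)\le3\,\ED(U,V)$.
By~\eqref{eq:two}, the returned value thus lies between $\ED(U,V)$ and $6\alpha\cdot\ED(U,V)$.
Rescaling $\eps$ gives the stated time bounds.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:stage}}\label{sec:stage}
Let $B=\ell/w$, so that $2\le B\le L$.
Applying Lemma~\ref{lem:oracle} to the given spanner, we obtain a pseudometric $\delta$ on the positions of $T$ with $\ED_w\le\delta\le\alpha'\cdot\ED_w$, where $\alpha'=\ceil{2(\kappa+1)\alpha}$.

Fix powers of two $R\le\ell$ and $K$.
Here, $R$ is the distance that we want to detect, and $K$ is a slack parameter chosen at the end.
We define three more powers of two:
\[g=\max(1,R/B),\qquad \gamma=\min(w,16BKR),\qquad M=\gamma/g.\]
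Since $R/B\le g\le\min(w,R)$, we have $1\le M\le16B^2K$.

We map each position $x$ to a string $\varphi(x)$ whose letters are positions of $T$, taken modulo $n$.
The string consists of \emph{runs} $t=-1,0,\ldots,B-1$, each of length $M$.
For $o\in[0\dd M)$, letter $o$ of run $t$ has index $j=tM+o$ and equals $x+i_j$, where
\[ i_j=\begin{cases}0&\text{if }t=-1,\\ tw+og&\text{if }0\le t\le B-2,\\ \ell-w&\text{if }t=B-1.\end{cases}\]
Each letter thus stands for a length-$w$ fragment inside $T[x\dd x+\ell)$.
We call runs $0,\ldots,B-2$ \emph{inner}.
In this subsection, $\WD$ is the weighted edit distance with indel cost $\gamma$ and substitution cost $\mu=\min(\delta,4KR)$.
The next two lemmas show that $\WD/M$ behaves like $\ED_\ell$ around the threshold $R$.

\begin{lemma}\label{lem:yes}
If $\ED_\ell(x,y)\le R$, then $\WD(\varphi(x),\varphi(y))\le20\alpha'RM$.
\end{lemma}
\begin{proof}
We align the two first runs letter by letter, and likewise the two last runs.
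By trimming, each such pair of letters costs at most $\alpha'R$, for a total of $2\alpha'RM$.

For the inner runs, take $c$ and $u$ from Fact~\ref{fct:wide}(b), applied to $\ED_\ell(x,y)\le R$; note that $|u|\le2R/g$.
We extend the inner part of $\varphi(y)$ by arbitrary letters on both sides.
Then we apply stitching with one-letter pieces, giving index $j$ the shift $u_j=u(i_j)$.
The changes of shift contribute at most $2\gamma\cdot2R/g=4RM$.

Call an inner index $j$ \emph{regular} if $j+u_j$ is inner and $i_{j+u_j}=i_j+gu_j$.
A regular index contributes at most
\[\delta(x+i_j,\,y+i_j+gu_j)\le\alpha'\big(2(c(i_j+w)-c(i_j))+4(g-1)\big).\]
For a fixed $o$, the intervals $[i_j\dd i_j+w)$ with $j=tM+o$ inner are disjoint.
Since $g-1\le R/B$, these indices contribute at most $6\alpha'R$.
All regular indices thus contribute at most $6\alpha'RM$.

If $\gamma=w$, then $i_j=jg$ for every inner $j$.
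An index can then be irregular only if it is among the first or the last $2R/g$ inner indices.
Each costs at most $2\gamma$, so together they contribute at most $8RM$.
Otherwise, $\gamma=16BKR$.
An index can then be irregular only if it is among the first or the last $2R/g$ indices of its run.
Each costs at most $4KR$, so together they contribute at most $B\cdot\frac{4R}{g}\cdot4KR=RM$.
The total is at most $(8\alpha'+12)RM\le20\alpha'RM$.
\end{proof}

\begin{lemma}\label{lem:no}
If $\WD(\varphi(x),\varphi(y))\le KRM$, then $\ED_\ell(x,y)\le32KR$.
\end{lemma}
\begin{proof}
Fix an optimal alignment.
It leaves at most $KRM/\gamma=KR/g$ letters unaligned.
Hence, the displacements $j'-j$ of the aligned index pairs $(j,j')$, read from left to right and starting from $0$, have total variation at most $KR/g$.
The \emph{charge} of a letter of $\varphi(x)$ is its substitution cost if it is aligned, and $\gamma$ otherwise.
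The charges sum to at most $KRM$.
We distinguish two cases.

\paragraph*{Case $\gamma\ge4KR$}
Here $M\ge4$, and all displacements have absolute value at most $M/4$.
By averaging, there is $o\in[M/4\dd3M/4)$ such that the letters $tM+o$, for $t\in[-1\dd B)$, have total charge at most $2KR$.
None of them is unaligned, because $\gamma>2KR$.
By the bound on displacements, letter $tM+o$ is aligned with a letter $tM+o_t$ of the same run.
Its charge is below $4KR$, so it equals the $\delta$-distance of the two letters and bounds their $\ED_w$-distance.

For an inner run $t$, the charge thus bounds $\ED_w(x+tw+og,\,y+tw+og+s_t)$, where $s_t=g(o_t-o)$.
The shifts $s_t$ have total variation at most $KR$.
By stitching, $\ED_{\ell-w}(x+og,y+og)$ is at most $2KR$ plus the selected charges of the inner runs.
What remains are a prefix of length $og$ and a suffix of length $w-og$.
By trimming, their distances are at most $\ED_w(x,y)$ and $\ED_w(x+\ell-w,y+\ell-w)$, which are bounded by the selected charges of the first and the last run.
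Therefore, $\ED_\ell(x,y)\le4KR$.

\paragraph*{Case $\gamma<4KR$}
Here $\gamma=w$, so $i_j=jg$ for all inner $j$.
Over all indices $j$, the difference $i_j-jg$ is non-increasing and lies in $[-w\dd w]$.
By averaging, there is $o\in[0\dd M)$ such that the inner letters $tM+o$ have total charge at most $KR$.
We define shifts $s_t$ for the inner runs, starting with $s_{-1}=0$.
If $j=tM+o$ is aligned with $j'$, we set
\[s_t=i_{j'}-i_j=(j'-j)g+(i_{j'}-j'g).\]
If $j$ is unaligned, we set $s_t=s_{t-1}$.
In both cases, $\ED_w(x+tw+og,\,y+tw+og+s_t)$ is at most the charge of $j$: in the first case the charge is a value of $\delta$, and in the second case it is $w$.
The shifts have total variation at most $KR+3w$.
The remaining prefix and suffix have total length $w$.
Stitching gives $\ED_\ell(x,y)\le KR+2(KR+3w)+w<32KR$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:stage}]
We first add a star of weight $0$ on the occurrences of each length-$\ell$ substring of $T$.
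Sorting with LCE queries finds these in $\Ohtilde(n)$ time.
Then we do the following for each power of two $R\le\ell$.

We pad all strings $\varphi(x)$ with the same suffix so that their common length $m\le4BM$ is a power of two.
By trimming and subadditivity, this does not change their distances.
Let $T'$ be the concatenation of the padded strings for $x=0,\ldots,n-1$.
For polylogarithmic $K$, we have $m=\Ohtilde(L^3)$, so $T'$ has length $N=nm\le n^2$.
In $T'$, we have $\WD_m(xm,ym)=\WD(\varphi(x),\varphi(y))$.

Next, we construct an $\Oh(1)$-spanner of $\WD_1=\min(\delta,4KR,2\gamma)$ on the positions of $T'$.
Position $xm$ holds the letter $x$, and we join it to all other occurrences of this letter by edges of weight $0$.
We copy the given spanner onto the positions $xm$, multiplying its weights by $2(\kappa+1)$.
By Lemma~\ref{lem:oracle}, the resulting distances lie between $\delta$ and $2(\kappa+1)\delta$.
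Finally, we add a star of weight $\min(4KR,2\gamma)$ on all positions.

Since $\WD_m\le2\gamma m$, Proposition~\ref{prp:spanner}(b) with threshold $2\gamma m$ yields a $\lambda$-spanner $G'$ of $\WD_m$ in $n^{1+\Oh(\eps)}$ time.
The integer $\lambda=\Oh(\log n)$ depends only on $n$ and $\eps$.
We can therefore define $K$ in advance as the least power of two with $K\ge20(\kappa+2)\lambda\alpha'$, so that $K=\Oh(\alpha\log n)$.
We apply Lemma~\ref{lem:cover} to $G'$ at scale $s=20\lambda\alpha'RM$.
For each cluster $C$, we add to the output graph a star of weight $32KR$ on the set
\[Z_C=\{x\in[0\dd n):\dist_{G'}(xm,C)\le s\}.\]

If $x,y\in Z_C$, then $\WD(\varphi(x),\varphi(y))\le(\kappa+2)s\le KRM$.
By Lemma~\ref{lem:no}, every edge of the output graph thus has weight at least the $\ED_\ell$-distance between its endpoints.
Conversely, suppose that $R/2<\ED_\ell(x,y)\le R$.
By Lemma~\ref{lem:yes}, $\dist_{G'}(xm,ym)\le s$, so $x,y\in Z_C$ for the cluster $C$ of $xm$.
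Their distance in the output graph is at most $64KR<128K\cdot\ED_\ell(x,y)$.

The output graph is therefore a $128K$-spanner of $\ED_\ell$.
For each of the $\Oh(\log n)$ values of $R$, a position belongs to $\Oh(b\log n)$ sets $Z_C$, so the graph has size $\Ohtilde(bn)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKO10}
Alexandr Andoni, Robert Krauthgamer, and Krzysztof Onak.
Polylogarithmic approximation for edit distance and the asymmetric query complexity.
In \emph{FOCS 2010}, pages 377--386.

\bibitem{AN20}
Alexandr Andoni and Negev Shekel Nosatzki.
Edit distance in near-linear time: it's a constant factor.
In \emph{FOCS 2020}.

\bibitem{AO12}
Alexandr Andoni and Krzysztof Onak.
Approximating edit distance in near-linear time.
\emph{SIAM Journal on Computing}, 41(6):1635--1648, 2012.

\bibitem{AR15}
Alexandr Andoni and Ilya Razenshteyn.
Optimal data-dependent hashing for approximate near neighbors.
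In \emph{STOC 2015}.

\bibitem{ABCP98}
Baruch Awerbuch, Bonnie Berger, Lenore Cowen, and David Peleg.
Near-linear time construction of sparse neighborhood covers.
\emph{SIAM Journal on Computing}, 28(1):263--277, 1998.

\bibitem{AP90}
Baruch Awerbuch and David Peleg.
Sparse partitions.
In \emph{FOCS 1990}.

\bibitem{BI18}
Arturs Backurs and Piotr Indyk.
Edit distance cannot be computed in strongly subquadratic time (unless SETH is false).
\emph{SIAM Journal on Computing}, 47(3):1087--1097, 2018.

\bibitem{BJKK04}
Ziv Bar-Yossef, T.~S. Jayram, Robert Krauthgamer, and Ravi Kumar.
Approximating edit distance efficiently.
In \emph{FOCS 2004}, pages 550--559.

\bibitem{BES06}
Tu\u{g}kan Batu, Funda Erg\"un, and S.~Cenk Sahinalp.
Oblivious string embeddings and edit distance approximations.
In \emph{SODA 2006}, pages 792--801.

\bibitem{BEGHS18}
Mahdi Boroujeni, Soheil Ehsani, Mohammad Ghodsi, MohammadTaghi Hajiaghayi, and Saeed Seddighin.
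Approximating edit distance in truly subquadratic time: Quantum and MapReduce.
In \emph{SODA 2018}, pages 1170--1189.

\bibitem{CDGKS18}
Diptarka Chakraborty, Debarati Das, Elazar Goldenberg, Michal Kouck\'y, and Michael Saks.
Approximating edit distance within constant factor in truly sub-quadratic time.
In \emph{FOCS 2018}, pages 979--990.

\bibitem{GKS19}
Elazar Goldenberg, Robert Krauthgamer, and Barna Saha.
Sublinear algorithms for gap edit distance.
In \emph{FOCS 2019}, pages 1101--1120.

\bibitem{Ind01}
Piotr Indyk.
On approximate nearest neighbors under $\ell_\infty$ norm.
\emph{Journal of Computer and System Sciences}, 63(4):627--638, 2001.

\bibitem{KS20}
Tomasz Kociumaka and Barna Saha.
Sublinear-time algorithms for computing \& embedding gap edit distance.
In \emph{FOCS 2020}. arXiv:2007.12762.

\bibitem{KoS23}
Michal Kouck\'y and Michael Saks.
Simple, deterministic, fast (but weak) approximations to edit distance and Dyck edit distance.
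In \emph{SODA 2023}.

\bibitem{LV88}
Gad~M. Landau and Uzi Vishkin.
Fast string matching with $k$ differences.
\emph{Journal of Computer and System Sciences}, 37(1):63--78, 1988.

\bibitem{Lev65}
Vladimir~I. Levenshtein.
Binary codes capable of correcting deletions, insertions and reversals.
\emph{Doklady Akademii Nauk SSSR}, 163(4):845--848, 1965.

\bibitem{MR26}
Xiao Mao and Aviad Rubinstein.
Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time, 2026.
arXiv:2603.29702.

\bibitem{Mat96}
Ji\v{r}\'i Matou\v{s}ek.
On the distortion required for embedding finite metric spaces into normed spaces.
\emph{Israel Journal of Mathematics}, 93:333--344, 1996.

\bibitem{OAI26}
OpenAI.
An almost-linear approximation scheme for edit distance.
Preprint, September 2026. \url{https://github.com/openai/math}.

\bibitem{OR07}
Rafail Ostrovsky and Yuval Rabani.
Low distortion embeddings for edit distance.
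\emph{Journal of the ACM}, 54(5):23, 2007.

\bibitem{RTZ05}
Liam Roditty, Mikkel Thorup, and Uri Zwick.
Deterministic constructions of approximate distance oracles and spanners.
In \emph{ICALP 2005}.

\bibitem{TZ05}
Mikkel Thorup and Uri Zwick.
Approximate distance oracles.
\emph{Journal of the ACM}, 52(1):1--24, 2005.

\end{thebibliography}

\end{document}
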